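\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\newcommand{\C}{{\mathbf C}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\hd}[1]{\par\bigskip\bigskip\centerline{\bf #1}\par\bigskip\noindent}
\newcommand{\pg}[1]{\par\medskip\noindent{\bf #1}}
\begin{document}
\title{Sections of fibrations with small critical locus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $f:X\to\PP^1$ be a fibration of a smooth proper complex algebraic space. Assume that the maximal rationally connected quotient of its geometric generic fiber has dimension $q$ and admits a good minimal model. We show that $f$ has a section if its critical locus, outside one fiber, has codimension at least $q+2$. This bound is optimal for every $q\ge1$. The existence of sections was known for smooth projective morphisms by symplectic methods. Our proof is Hodge-theoretic, and it allows non-projective total spaces and any number of singular fibers. Over $\C^*$ or an elliptic curve we get sections after a finite \'etale base change. The assumption on minimal models is automatic for $q\le3$, but we do not remove it in general. It is not needed for the main step, an Arakelov inequality for all fibrations dominated by $f$.
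\end{abstract}
\maketitle

\hd{Introduction}%
Let $X$ be a connected smooth proper algebraic space over $\C$, for instance a projective manifold. Let $f:X\to B$ be a surjective morphism with connected fibers onto a smooth projective curve. There is a factorization
$$X\buildrel\pi\over\dashrightarrow Z\buildrel g\over\longrightarrow B,$$
where $Z$ is smooth and projective, $\pi$ is dominant with rationally connected general fibers, and the general fibers of $g$ are not uniruled. This is the relative maximal rationally connected quotient (see [Ca], [KMM], [Ko1, IV.5], and [GHS] for the last property). Set $q:=\dim Z-1$. We consider the following condition.

\medskip\noindent
(G)\quad The geometric generic fiber of $g$ has a good minimal model.

\medskip\noindent
The minimal model and abundance conjectures predict that (G) always holds. It is a theorem if $q\le3$ (see [Ko2]), if the fiber is of general type [BCHM], and more generally if the fiber has Kodaira dimension at least $\max(q-3,0)$ (see [La]).

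We say that $b\in B$ is a {\it $q$-critical value} if $f^{-1}(b)$ contains an irreducible component of the critical locus of $f$ whose codimension in $X$ is at most $q+1$. For a finite set $S\subset B$, put
$$e(B,S):=\deg\omega_B(S).$$
Thus $e(B,S)\le0$ if and only if $B\setminus S$ is $\PP^1$, $\C$, $\C^*$, or an elliptic curve.

\pg{Theorem~1.} {\it Assume {\rm(G)}. Let $S\subset B$ be a finite set containing the $q$-critical values of $f$, and assume $e(B,S)\le0$. Then there are a finite Galois covering $B'\to B$, \'etale over $B\setminus S$, and a smooth projective variety $F$ such that $Z\times_BB'$ is birational over $B'$ to $F\times B'$. Moreover $X\times_BB'\to B'$ has a section through a general point.}

\medskip
Since $\PP^1$ and $\C$ are simply connected, this gives:

\pg{Corollary~1.} {\it Assume {\rm(G)} and $B=\PP^1$. If $f$ has at most one $q$-critical value, then $f$ has a section through a general point of $X$.}

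\medskip
The existence of a section was known at the two ends of the range of $q$. For $q=0$ it is the theorem of Graber, Harris and Starr [GHS], which needs no condition on the critical locus, and which we use. For $q=\dim X-1$ every critical value is $q$-critical. A smooth projective morphism to $\PP^1$ has a section by the work of Seidel [Se] and McDuff [Mc] on Hamiltonian fibrations (see also [LMP]). Pieloch [Pi] allowed one singular fiber, and he found rational multisections in the case of two singular fibers under a condition on $c_1(X)$. These theorems do not require (G). They are proved with pseudo-holomorphic curves, and depend on a symplectic form and on the local triviality of $f$. It is a known problem to find a proof within algebraic geometry.

Theorem~1 gives such a proof whenever (G) holds, and it reaches three situations not covered by those results. First, $X$ need not be K\"ahler. Second, the base may be an elliptic curve, or $\C^*$ with no condition on $c_1(X)$. Third, as soon as the fibers are uniruled, $f$ may have any number of singular fibers. Indeed $q\le\dim X-2$ in that case, so isolated critical points give no $q$-critical values.

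\pg{Corollary~2.} {\it Let $B=\PP^1$. Assume that one of the following holds.

{\rm(i)} The morphism $f$ is smooth.

{\rm(ii)} The general fiber of $f$ is uniruled, and the critical points of $f$ are isolated.

\noindent
Then $f$ has a section provided that {\rm(G)} holds. In particular, it has a section if $\dim X\le4$ in case {\rm(i)}, and if $\dim X\le5$ in case {\rm(ii)}.}

\medskip
The codimension in the definition of $q$-critical values cannot be improved. For any $1\le q<\dim X$ there are fibrations over $\PP^1$ which satisfy (G), have a critical locus of codimension $q+1$, and have no section (see Remark~(3.5)(i)).

We deduce Theorem~1 from an inequality in which neither (G) nor rational connectedness appears. Let $g:Z\to B$ be any surjective morphism from a connected smooth projective variety such that $\Delta:=g^{-1}(S)_{\rm red}$ has simple normal crossings. Set
$$\omega_g:=\omega_Z(\Delta)\otimes g^*\omega_B(S)^{-1}.$$
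This is $\omega_{Z/B}$ if the fibers over $S$ are reduced.

\pg{Theorem~2.} {\it Let $\pi:X\dashrightarrow Z$ be any dominant rational map over $B$, with $Z$ as above of dimension $q+1$. Assume that $S$ contains the $q$-critical values of $f$. Then for every $m>0$ and every nonzero subsheaf $\EE\subset g_*\omega_g^{m}$, we have}
$$\frac{\deg\EE}{{\rm rank}\,\EE}\le\frac{mq}{2}\,\max\bigl(e(B,S),0\bigr).$$

\medskip
For $X=Z$ this is an inequality of Viehweg and Zuo [VZ1], [VZ2], and we follow their method of mapping a Higgs sheaf built from $f$ to the Hodge bundles of a cyclic covering. The new feature is that singular fibers of $g$ over $B\setminus S$ do not contribute, however bad they are. We work on $X$ with forms of degree $q$, rather than with forms of top degree. The division lemma of de Rham [dR] shows that $\pi^*\omega_g$ maps into the sheaf of relative $q$-forms. It also shows that the Kodaira--Spencer maps in degree $q$ have no poles over $B\setminus S$.

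Section~1 recalls the division lemma and the needed facts on Hodge bundles and isotriviality. Theorem~2 is proved in Section~2. Theorem~1 is proved in Section~3, which ends with examples and with an account of where (G) is used.

\hd{1. Relative forms and Hodge bundles}%
This section fixes notation and states the results that we quote.

\pg{1.1.~Relative logarithmic forms.} Let $q\ge0$, and let $S\subset B$ be a finite set containing the $q$-critical values of $f$. Assume that $D:=f^{-1}(S)_{\rm red}$ has normal crossings. This can be achieved by blowing up over $S$, which affects neither Theorem~1 nor Theorem~2. Set
$$\Omega^p:=\Omega^p_X(\log D),\qquad P:=f^*\omega_B(S),\qquad \Omega_f^p:=\Omega^p/(P\wedge\Omega^{p-1}).$$
The morphism $df:P\to\Omega^1$ does not vanish at any point of $D$, since there $f^*(dt/t)=\sum a_i\,dx_i/x_i$ with $a_i>0$ in suitable analytic coordinates. Its zero locus is therefore the critical locus of $f$ over $B\setminus S$, which is empty or has codimension at least $q+2$.

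The local rings of $X$ are Cohen--Macaulay. So the Koszul complex
$$\cdots\longrightarrow P\otimes\Omega^{p-1}\buildrel{df\wedge}\over\longrightarrow\Omega^p\buildrel{df\wedge}\over\longrightarrow P^{-1}\otimes\Omega^{p+1}\longrightarrow\cdots$$
is exact at $\Omega^p$ for $p\le q+1$ (see [dR], [Ei, Thm.~17.4]). Exactness for $p\le q$ gives short exact sequences
$$0\to P\otimes\Omega_f^{p-1}\to\Omega^p\to\Omega_f^p\to0\qquad(p\le q+1).
\leqno(1.1.1)$$
Exactness for $p=q+1$ then gives
$$P\otimes\Omega_f^q={\rm Ker}\bigl(df\wedge:\Omega^{q+1}\to P^{-1}\otimes\Omega^{q+2}\bigr).
\leqno(1.1.2)$$
The sheaves $\Omega_f^p$ need not be locally free. They do not change if regular values of $f$ are added to $S$.

\pg{1.2.~Hodge bundles.} Let $h:Y\to B$ be a surjective morphism from a connected smooth projective variety; its fibers may be disconnected. Let $T\subset B$ be a finite set such that $h$ is smooth over $B\setminus T$ and $h^{-1}(T)_{\rm red}$ has simple normal crossings. Define $\Omega_h^p$ as in (1.1), using $T$. By Steenbrink [St], the sheaves
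$$\EE^i:=R^ih_*\Omega_h^{q-i}\qquad(0\le i\le q)$$
are locally free. They are the graded pieces of the Hodge filtration on the Deligne extension of $R^qh_*\C|_{B\setminus T}$ whose residues have eigenvalues in $[0,1)$. The connecting morphisms of (1.1.1) for $h$ give the Higgs field
$$\theta:\EE^i\to\EE^{i+1}\otimes\omega_B(T).$$
The associated parabolic Higgs bundle is polystable of parabolic degree zero [Si]. Its weights are non-negative, so the degree of a subsheaf is at most its parabolic degree. Hence, for every coherent subsheaf $\EE'\subset\bigoplus_i\EE^i$,
$$\theta(\EE')\subset\EE'\otimes\omega_B(T)\quad\Longrightarrow\quad\deg\EE'\le0.
\leqno(1.2.1)$$

\pg{1.3.~Isotriviality.} Set $K:=\C(B)$. Let $g:Z\to B$ be a surjective morphism with connected fibers from a smooth projective variety. It is {\it birationally isotrivial} if $Z_{\Kb}$ is birational to $F_{\Kb}$ for some variety $F$ over $\C$. We use two theorems.

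\smallskip
(a) (Kawamata [Ka, Thm.~1.1].) If $Z_{\Kb}$ has a good minimal model and $g$ is not birationally isotrivial, then $\deg g_*\omega_{Z/B}^m>0$ for some $m>0$.

\smallskip
(b) (Hanamura [Ha].) A non-uniruled complex variety has a smooth projective model $F$ such that the reduced scheme ${\rm Bir}(F)_{\rm red}$ of birational automorphisms is a group scheme locally of finite type. Its identity component is the abelian variety ${\rm Aut}^0(F)$.

\hd{2. Proof of Theorem~2}%
We keep the notation and assumptions of (1.1). We first bound the positivity of a line bundle mapping to $\Omega_f^q$, and then construct such a line bundle from $\pi$.

\pg{2.1.~Proposition.} {\it Let $L$ be a line bundle on $X$ with a generically injective morphism $L\to\Omega_f^q$. Let $A$ be a $\Q$-divisor on $B$ such that $L^m\otimes f^*\OO_B(-mA)$ has a nonzero section for some $m>0$ with $mA$ integral. Then}
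$$\deg A\le\frac q2\,\max\bigl(e(B,S),0\bigr).$$

\medskip\noindent
{\it Proof.} If $e(B,S)<0$, we add one or two regular values to $S$ so that $e(B,S)=0$. Thus we may assume $e:=e(B,S)\ge0$.

Suppose first that $A$ is integral. Set $N:=L\otimes f^*\OO_B(-A)$, and take a nonzero section $s$ of $N^m$. Choose an irreducible component of the hypersurface $\{y^m=s\}$ in the total space of $N$. By Chow's lemma and resolution of singularities, it is the image of a birational morphism from a smooth projective variety $Y$. We get a generically finite surjective morphism $\mu:Y\to X$ and a nonzero section of $\mu^*N$, that is, an injection
$$\mu^*N^{-1}\hookrightarrow\OO_Y.
\leqno(2.1.1)$$
After further blow-ups, $h:=f\mu$ satisfies the assumptions of (1.2) for some $T\supset S$.

Tensor (1.1.1) with $N^{-1}$. The pull-back of logarithmic forms, multiplied by (2.1.1), maps this exact sequence to the sequence (1.1.1) for $h$. Setting
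$$\FF^i:=R^if_*(\Omega_f^{q-i}\otimes N^{-1}),$$
we obtain commutative diagrams of connecting morphisms
$$\begin{CD}\FF^i@>{\tau}>>\FF^{i+1}\otimes\omega_B(S)\\
@V{\rho}VV @VV{\rho\otimes\iota}V\\
\EE^i@>{\theta}>>\EE^{i+1}\otimes\omega_B(T),\end{CD}
\leqno(2.1.2)$$
where $\iota:\omega_B(S)\to\omega_B(T)$ is the inclusion.

The morphism $L\to\Omega_f^q$ gives a morphism $\OO_B(A)\to\FF^0$. Applying $\tau$ $i$ times and then $\rho$, we get
$$u_i:\OO_B(A)\otimes\omega_B(S)^{-i}\to\EE^i.$$
We have $u_0\ne0$, since $\mu$ is generically \'etale and (2.1.1) is generically an isomorphism. By (2.1.2), $\theta u_i$ is obtained from $u_{i+1}$ by tensoring with $\iota$. In particular $u_i=0$ implies $u_{i+1}=0$.

Let $k\le q$ be the largest integer with $u_k\ne0$. Then $u_0,\dots,u_k$ are injective because the $\EE^i$ are locally free. The direct sum of their images is stable under $\theta$. By (1.2.1),
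$$(k+1)\deg A-\frac{k(k+1)}2\,e\le0.$$
So $\deg A\le ke/2\le qe/2$.

Now let $A$ be arbitrary. Since $e\ge0$, the curve $B\setminus S$ has connected finite \'etale coverings of arbitrarily large degree $d$. Let $\nu:B'\to B$ be the completion of one of them, and $S':=\nu^{-1}(S)$. Then $\omega_{B'}(S')=\nu^*\omega_B(S)$. Resolve $X\times_BB'$ over $S'$ to get $f':X'\to B'$ as in (1.1), with projection $p:X'\to X$. The $q$-critical values of $f'$ lie in $S'$, and the pull-back of logarithmic forms gives a generically injective morphism $p^*L\to\Omega^q_{f'}$.

Choose an integral divisor $A'$ on $B'$ with
$$d\deg A-1\le\deg A'<d\deg A.$$
Then $\nu^*A-A'$ is ample, so $(p^*L,A')$ satisfies the hypothesis of the proposition. The integral case gives $d\deg A-1\le qde/2$. Dividing by $d$ and letting $d\to\infty$ proves the proposition.

\pg{2.2.~Pull-back of the canonical bundle.} Let $\pi:X\dashrightarrow Z$ be as in Theorem~2. It is defined on an open subset $X^\circ$ whose complement has codimension at least two. Since $X$ is smooth, $\pi^*\omega_g$ extends to a line bundle $L$ on $X$.

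We have $\pi^{-1}(\Delta)=D\cap X^\circ$ as sets. So logarithmic $(q+1)$-forms on $Z$ pull back to sections of $\Omega^{q+1}$ over $X^\circ$. The resulting morphism of vector bundles extends across $X\setminus X^\circ$ to
$$P\otimes L\to\Omega^{q+1}.
\leqno(2.2.1)$$
It is injective, since $\pi$ is generically smooth. Its composition with $df\wedge$ vanishes, since $df=\pi^*dg$ and $Z$ has no nonzero forms of degree $q+2$. By (1.1.2) it therefore defines an injection
$$L\hookrightarrow\Omega_f^q.
\leqno(2.2.2)$$
No property of the fibers of $g$ over $B\setminus S$ has been used.

\pg{2.3.~End of the proof.} Suppose that $\EE\subset g_*\omega_g^m$ violates the inequality of Theorem~2. Replacing $\EE$ by the first step of its Harder--Narasimhan filtration, we may assume it semistable. Choose a $\Q$-divisor $A$ on $B$ with
$$\frac q2\,\max\bigl(e(B,S),0\bigr)<\deg A<\frac{\deg\EE}{m\,{\rm rank}\,\EE}.$$
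For $l$ large and divisible, ${\rm Sym}^l\EE\otimes\OO_B(-lmA)$ is semistable of large slope, and hence globally generated. The multiplication map ${\rm Sym}^l\EE\to g_*\omega_g^{lm}$ is nonzero because $Z$ is integral. So $\omega_g^{lm}\otimes g^*\OO_B(-lmA)$ has a nonzero section.

Its pull-back to $X^\circ$ extends to a nonzero section of $L^{lm}\otimes f^*\OO_B(-lmA)$ on $X$. In view of (2.2.2), this contradicts Proposition~(2.1). Theorem~2 follows.

\hd{3. Proof of Theorem~1}%
Now $Z$ is the relative maximal rationally connected quotient, and the assumptions of Theorem~1 are in force. We choose $Z$ so that $g^{-1}(S)_{\rm red}$ has simple normal crossings. Theorem~2 is applied twice, first to show that $g$ is birationally isotrivial and then to show that its monodromy is unramified outside $S$.

\pg{3.1.~Isotriviality of $g$.} For this step only, we enlarge $S$ so that $e(B,S)=0$. Then either $B$ is elliptic and $S$ is empty, or $(B,S)=(\PP^1,\{0,\infty\})$.

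In the second case we make a base change $t\mapsto t^d$ such that $Z$ acquires a smooth projective model with reduced simple normal crossing fibers over $0$ and $\infty$ (see [KKMS]). This base change is \'etale over $\C^*$. So it preserves the hypotheses, after resolving $X$ over $S$. It also leaves $Z_{\Kb}$ unchanged.

In both cases we now have $\omega_g=\omega_{Z/B}$. Theorem~2 gives $\deg g_*\omega_{Z/B}^m\le0$ for all $m>0$. By (G) and (1.3)(a), $g$ is birationally isotrivial. We return to the original $B$, $S$, $X$ and $Z$.

\pg{3.2.~Reduction to a finite group.} Fix a birational map $Z_{\Kb}\dashrightarrow F_{\Kb}$, with $F$ as in (1.3)(b). Set $\Gamma:={\rm Gal}(\Kb/K)$. Comparing the map with its conjugates gives a continuous cocycle
$$c:\Gamma\to{\rm Bir}(F)_{\rm red}(\Kb).$$
The group $\Gamma$ acts trivially on the group of components, so $c$ induces a homomorphism to the latter with finite image $\Pi$. Thus $c$ takes values in $\GG(\Kb)$, where $\GG$ is a complex algebraic group which is an extension of $\Pi$ by the abelian variety $J:={\rm Aut}^0(F)$.

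Let $J_{\rm tor}$ be the torsion subgroup of $J(\C)$. It is also the torsion subgroup of $J(\Kb)$. The quotients $J(\C)/J_{\rm tor}$ and $W:=J(\Kb)/J_{\rm tor}$ are $\Q$-vector spaces. Since $\Pi$ is finite, $\GG(\C)/J_{\rm tor}\to\Pi$ splits. We get a $\Gamma$-equivariant isomorphism
$$\GG(\Kb)/J_{\rm tor}\cong W\rtimes\Pi.$$
The first component of $c$ is a continuous cocycle with values in $W$, for the action of $\Gamma$ twisted by the second component. It is a coboundary, since $\Gamma$ is profinite and $W$ is a discrete $\Q$-vector space.

After composing our birational map with a suitable element of $J(\Kb)$, we may therefore assume that $c$ takes values in $\GG(\C)$. Then $c$ is a continuous homomorphism, and its image is a finite group $G$ of birational automorphisms of $F$. Its kernel defines a Galois covering $B'\to B$ with group $G$, and
$$\C(Z)=\C(F\times B')^G,
\leqno(3.2.1)$$
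where $G$ acts diagonally. Note that $G$ acts faithfully on $\C(F)$. In particular $Z\times_BB'$ is birational to $F\times B'$ over $B'$.

\pg{3.3.~The covering is \'etale outside $S$.} By (G), $F$ has a nonzero pluricanonical form. The product of its translates is a nonzero $G$-invariant form $\sigma\in H^0(F,\omega_F^m)$. By (3.2.1) it defines a rational section $\eta$ of $\omega_g^m$. This is regular on the generic fiber of $g$, by the birational invariance of pluricanonical forms.

Let $E$ be an irreducible component of a fiber $g^{-1}(b)$, and $t$ a local parameter at $b$. Then $\eta\,(dt/t)^m$ is a rational $m$-canonical form on $Z$. Set
$$w_E:=\ord_E\bigl(\eta\,(dt/t)^m\bigr)+m.$$
By the definition of $\omega_g$, the order of $\eta$ as a section of $\omega_g^m$ is
$$\ord_E\,\eta=\begin{cases}w_E&\hbox{if}\ b\in S,\\ w_E+m(\ord_E\,t-1)&\hbox{if}\ b\notin S.\end{cases}
\leqno(3.3.1)$$

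Let $E'$ be a divisorial valuation of $\C(F\times B')$ over $E$, with ramification index $r'$. Its center on $B'$ is a point $b'$ over $b$. Let $u$ be a local parameter at $b'$. Near $F\times\{b'\}$ the pull-back of $\eta\,(dt/t)^m$ is a unit times $\sigma\,(du/u)^m$. The Hurwitz formula gives
$$r'w_E=\ord_{E'}\bigl(\sigma\,(du/u)^m\bigr)+m\ge m\,a(E'),
\leqno(3.3.2)$$
where $a(E')$ is the log discrepancy of $E'$ for the pair $(F\times B',F\times\{b'\})$. The variety and the divisor of this pair are smooth. Hence $a(E')\ge0$, with equality only if $E'=F\times\{b'\}$. So $w_E\ge0$, and $\eta$ is a regular section of $\omega_g^m$ by (3.3.1).

Suppose that $B'\to B$ has ramification index $r>1$ over a point $b\notin S$. We claim that $\ord_E\,\eta>0$ for every component $E$ of $g^{-1}(b)$. This is clear if $w_E>0$. If $w_E=0$, then $E'=F\times\{b'\}$ by (3.3.2). The inertia group of $E'$ in $G$ acts trivially on the residue field $\C(F)$, so it is trivial. Thus $r'=1$ and $\ord_E\,t=\ord_{E'}\,t=r>1$. The claim now follows from (3.3.1).

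For $l$ large, the divisor of $\eta^l$ therefore contains the scheme-theoretic fiber $g^*b$. This gives an injection $\OO_B(b)\hookrightarrow g_*\omega_g^{lm}$, which contradicts Theorem~2 since $e(B,S)\le0$. So $B'\to B$ is \'etale over $B\setminus S$.

\pg{3.4.~Construction of the sections.} Choose a smooth projective variety $X'$ with a birational morphism to $X\times_BB'$ such that $\pi$ induces a morphism $X'\to F\times B'$. Its general fibers are rationally connected. For general $y\in F$, the inverse image $X'_y$ of $\{y\}\times B'$ is thus a smooth projective variety whose general fiber over $B'$ is rationally connected.

By [GHS], $X'_y\to B'$ has a section. It then has a section through any given point of a general fiber (see [KMM], [Ko1, IV.6.10]). The $X'_y$ cover a dense open subset of $X'$. The images of these sections in $X\times_BB'$ are the required ones, and Theorem~1 is proved.

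\pg{3.5.~Remarks.} (i) Let $q\ge1$. Take an abelian variety $M$ of dimension $q+1$ with a very ample line bundle, and general sections $s_0,\dots,s_d$ of this bundle, where $d\ge q+1$. Let $Z\subset M\times\PP^1$ be the smooth hypersurface
$$\textstyle\sum_{i=0}^d s_i\,x^iy^{d-i}=0.$$
For a given point of $M\times\PP^1$, being a critical point of $Z\to\PP^1$ imposes $q+2$ independent linear conditions on the $s_i$. So there are finitely many critical points. The general fiber is of general type. Every rational curve in $M\times\PP^1$ is of the form $\{a\}\times\PP^1$, and none lies in $Z$ because the $s_i$ have no common zero.

Hence $Z\times\PP^k\to\PP^1$ has no section for any $k\ge0$. It satisfies (G). Its critical locus is nonempty by Corollary~1, and has codimension exactly $q+1$.

\smallskip
(ii) The covering in Theorem~1 is needed when $B\setminus S$ is not simply connected. Let $V'\to B\setminus S$ be a connected \'etale double covering, and let $C$ be an elliptic curve admitting no nonconstant morphism from $V'$. Divide $C\times V'$ by the involution which acts on $C$ by a translation of order two and on $V'$ by the covering involution. The quotient is smooth and projective over $B\setminus S$, and has no section.

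The Legendre family shows that the condition $e(B,S)\le0$ is needed for isotriviality. A Hopf surface fibered smoothly over $\PP^1$ shows that $X$ cannot be an arbitrary compact complex manifold.

\smallskip
(iii) Condition (G) was used only in (3.1), to apply Kawamata's theorem, and in (3.3), to find $\sigma$. In both places it supplies pluricanonical sections. The cyclic covering in Proposition~(2.1) needs such a section, whereas non-uniruledness by itself gives only the pseudo-effectivity of the canonical class. We have not proved the proposition for pseudo-effective $L-f^*A$. So Theorem~1 is unconditional in the cases listed after (G), and depends on (G) in the others.

\end{document}
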